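# The energy-critical Schrödinger equation outside non-convex obstacles, and outside convex obstacles in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing quintic Schrödinger equation is globally well-posed for all finite-energy data outside every smooth non-trapping obstacle in $\mathbb R^3$ whose rays are uniquely defined. We prove scattering, with spacetime bounds depending only on the energy, for a class of such obstacles that includes the star-shaped ones. We also prove scattering outside two balls, where a ray is trapped, and outside a strictly convex obstacle in every dimension $d\ge4$. Rays are allowed to refocus. The proof uses no parametrix, no nonlinear profile decomposition and no stability theory.

## 1. Introduction

Let $d\ge3$ and let $K\subset\mathbb R^d$ be compact with smooth boundary. Assume that $\Omega=\mathbb R^d\setminus K$ is connected, and let $\nu$ be the unit normal pointing into $\Omega$. We study

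$$i\partial_tu+\Delta u=F(u):=|u|^{\alpha}u,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in\mathcal H:=\dot H^1_0(\Omega),\tag{NLS}$$

where $\alpha=\frac4{d-2}$. The energy is $E(u)=\int\frac12|\nabla u|^2+\frac1{2^*}|u|^{2^*}$, with $2^*=\frac{2d}{d-2}$.

### Previous results

On $\mathbb R^d$ all finite-energy solutions are global and scatter. Following Bourgain's radial theorem [Bo], this was proved in [CKSTT, RV, V].

Outside an obstacle, large data were treated by Li, Smith and Zhang [LSZ] for radial solutions outside a ball, by Dodson [D] for convex obstacles in $d=4$, and by Killip, Visan and Zhang [KVZ1] for strictly convex obstacles in $d=3$. To my knowledge, two problems have remained open.

* **Non-convex obstacles.** For non-trapping obstacles in $\mathbb R^3$, only the local and small-data theory is known (Ivanovici–Planchon [IP], Blair–Smith–Sogge [BSS]). A concave piece of boundary is a mirror, and the dispersive estimate fails. As [KVZ1] explains, one must fear a solution that concentrates, spreads and is refocused indefinitely.
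* **Higher dimensions.** Dodson asked for the convex case in all dimensions. He expected $d>6$ to be far harder, because no stability theorem is available there.

There are two related results. Jao [J] proved global existence for non-trapping metrics on $\mathbb R^3$, with no boundary, and scattering for nearly flat metrics. Lafontaine and Laurent [LL] proved scattering for the critical *wave* equation outside certain pairs of convex obstacles. Their general theory assumes that rays do not reconcentrate.

### Results

A *ray* is the unit-speed projection to $\overline\Omega$ of a generalized bicharacteristic of Melrose and Sjöstrand [MS], [H, §24.3]. The obstacle is *non-trapping* if every ray leaves every compact set. It has *unique rays* if a ray is determined by its initial point and direction. This standard condition holds whenever no line is tangent to $\partial\Omega$ to infinite order. In particular it holds for all real-analytic obstacles and for generic smooth ones. *Strictly convex* means convex with positive principal curvatures.

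We consider three settings.

* **(I)** $d=3$, and $K$ is non-trapping with unique rays.
* **(II)** $d=3$, and $K$ is the union of two disjoint strictly convex bodies.
* **(III)** $d\ge4$, and $K$ is strictly convex.

We also use the following weakening of star-shapedness.

* **(M)** There is an affine field $X(x)=\mathsf Ax+\mathsf b$ with $X\cdot\nu\ge0$ on $\partial\Omega$, where $\mathsf A+\mathsf A^T$ is positive semidefinite and nonzero.

Put $r=\frac{2(d+2)}{d-2}$. Let $Y=L^4_tL^\infty_x$ if $d=3$, and $Y=L^r_{t,x}$ if $d\ge4$. Let $S(t)$ be the linear Dirichlet flow. Solutions are defined in §2.3.

**Theorem 1.** *Assume (I), (II) or (III).*

**(a)** *For every $u_0\in\mathcal H$, (NLS) has a unique global solution, which depends continuously on $u_0$. If $E(u)\le E$, then $\|u\|_{Y(I)}\le C(E)$ on every interval with $|I|\le1$.*

**(b)** *If (M) holds, then*
$$\|u\|_{Y(\mathbb R)}\le C(E)\quad\text{whenever }E(u)\le E.\tag{1.1}$$
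*Consequently there are $u_\pm\in\mathcal H$ with $\|u(t)-S(t)u_\pm\|_{\mathcal H}\to0$ as $t\to\pm\infty$.*

**(c)** *Without (M), for each $E$ there is $m(E)>0$ such that (1.1) and scattering hold when also $\|u_0\|_{L^2}\le m(E)$. Moreover, (1.1) holds for all data if and only if zero is the only solution whose orbit is precompact in $\mathcal H$.*

Star-shaped obstacles are non-trapping and satisfy (M) with $X=x-x_0$. Two balls with centres in $\{x_3=0\}$ satisfy (M) with $X=x_3e_3$. So we obtain large-data scattering:

* outside every star-shaped obstacle in $\mathbb R^3$ with unique rays;
* outside any two disjoint balls in $\mathbb R^3$;
* outside every strictly convex obstacle in every dimension $d\ge3$.

I do not prove scattering for all data outside an arbitrary non-trapping obstacle. Part (c) reduces that question to a rigidity statement. Setting (II), and only that setting, relies on the preprint [L].

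### Method

The first ingredient is a weak dispersive theorem that survives refocusing (Theorem 5). A mirror can focus all directions, but it cannot make all speeds arrive at the same time. Jao [J] used this principle without a boundary and credits it to Tataru; see also the extinction lemma of [IoP]. We implement it with reflection, gliding and trapping, and with sources that may approach the boundary.

The second ingredient is a counting argument. As in [Bo], each interval carrying a unit of spacetime norm contains a bubble. We show that unrelated bubbles draw on asymptotically orthogonal parts of the data, so Bessel's inequality bounds their number. The use of weak scattering in place of stability theory follows an idea of Kwak [Kw] on tori. The final step is a minimal-energy argument in the manner of Kenig and Merle [KM].

## 2. Preliminaries

Functions on a domain are extended by zero, and $\langle f,g\rangle_{\mathcal H}=\int\nabla f\cdot\nabla\bar g$. Let $\mathcal D$ consist of $\mathbb R^d$, the half-spaces, and the sets $(\Omega-x)/\lambda$ with $\lambda\in2^{\mathbb Z}$. On $D\in\mathcal D$, let $H$ be the nonnegative Dirichlet Laplacian and $S(t)=e^{-itH}$. Let $P_N=\psi(\sqrt H/N)$, $N\in2^{\mathbb Z}$, be a smooth Littlewood–Paley decomposition.

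Put $\gamma=\frac{d-2}2$ and $q=\frac{2(d+2)}d$. We use the following notation.

| | $Y$ | $p$ | $Y_0$ | $W$ | $W'$ | $\beta$ |
|---|---|---|---|---|---|---|
| $d=3$ | $L^4_tL^\infty_x$ | $4$ | $L^3_tL^\infty_x$ | $L^\infty_tL^2_x$ | $L^1_tL^2_x$ | $1/6$ |
| $d\ge4$ | $L^r_{t,x}$ | $r$ | $L^q_{t,x}$ | $L^q_{t,x}$ | $L^{q'}_{t,x}$ | $1$ |

With $\kappa=\gamma/(\gamma+\beta)$, both rows satisfy
$$\||b|^\kappa\|_Y=\|b\|_{Y_0}^\kappa,\qquad \||a|^\alpha b\|_{W'}\le\|a\|_Y^\alpha\|b\|_W.$$

### 2.1. Quoted results

**(Q1)** For $m\in C_c^\infty(0,\infty)$, the kernel of $m(\sqrt H/N)$ is $O(N^d\langle N(x-y)\rangle^{-d-1})$, uniformly in $D$. This is a standard consequence of the Gaussian bound for the Dirichlet heat kernel. It gives Bernstein's inequalities.

**(Q2)** There is $\sigma\in(0,\frac12]$ such that, for $\chi\in C_c^\infty(\mathbb R^d)$,
$$\|\chi S(t)f\|_{L^2(\mathbb R\times\Omega)}\lesssim\|(1+H)^{-\sigma/2}f\|_2.$$
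See [BGT] for (I) and (III), where $\sigma=\frac12$, and [Bu] for (II), where any $\sigma<\frac12$ works.

**(Q3)** In (I) and (II), $\|S(t)f\|_{L^3(\mathbb R;L^6(\Omega))}\lesssim\|(1+H)^{1/6}f\|_2$. For (I) this is [BSS, Theorem 1.1]. For (II) it follows by Sobolev embedding from the global $L^3_tL^{18/5}_x$ estimate of [L, Theorem 1.1].

**(Q4)** In (III), $\|S(t)f\|_{L^q(\mathbb R\times\Omega)}\lesssim\|f\|_2$ [I]. Also $\|\nabla f\|_\rho\sim\|H^{1/2}f\|_\rho$ for $1<\rho<d$ [KVZ2]. This range contains $q$ and $q'$.

**(Q5)** On $\mathbb R^d$, solutions are global and satisfy (1.1) [CKSTT, RV, V]. By odd reflection, the same holds on half-spaces.

**(Q6)** Let $e(x,\xi)$ be the point reached after length $|\xi|$ by the ray from $x$ in direction $\xi$. At the boundary, a direction is identified with its mirror image. When rays are unique, $e$ is continuous on $\overline\Omega\times\mathbb R^d$. If $f\in L^2$ has compact support in $\Omega$, then $\cos(s\sqrt H)f$ is smooth up to the boundary near $(s,y)$, unless $y=e(x,\pm s\xi/|\xi|)$ for some $(x,\xi)\in WF(f)$. See [MS] and [H, §24.3 and Theorem 24.5.3].

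We also use the elementary inequality
$$\int\chi^2|\nabla z|^2\lesssim\int\chi^2|z||Hz|+\int|\nabla\chi|^2|z|^2.\tag{2.1}$$

### 2.2. Linear estimates

**Lemma 2.** *Let $D\in\mathcal D$ and $(i\partial_t-H)u=\Phi$. Put $b=\sup_NN^\beta|P_Nu|$. Then, uniformly in $D$ and the time interval,*
$$\|u\|_{L^\infty\mathcal H}+\|\nabla u\|_W+\|b\|_{Y_0}+\Big\|\sum_N|P_Nu|\Big\|_Y\lesssim\|u(t_0)\|_{\mathcal H}+\|\nabla\Phi\|_{W'}.$$

*Proof.* By scaling we treat $D=\Omega$. The same argument applies on $\mathbb R^d$ with the classical Strichartz estimates, and half-spaces follow by reflection.

First let $N\le1$ and $z=S(t)P_Nf$. Take $\chi\in C_c^\infty$ equal to $1$ near $K$. By (Q2) and (2.1), the norms of $\chi z$ in $L^2_tH^1_x$ and of $[\Delta,\chi]z$ in $L^2_{t,x}$ are $O(\|P_Nf\|_2)$. The function $(1-\chi)z$ solves the free equation with the compactly supported forcing $-[\Delta,\chi]z$. The endpoint estimate of [KT] therefore gives $\|z\|_{L^2L^{2^*}}\lesssim\|P_Nf\|_2$. By Bernstein,
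$$\|S(t)P_Nf\|_{L^2L^\infty}\lesssim N^\gamma\|P_Nf\|_2\qquad(N\le1).\tag{2.2}$$

If $d=3$, then $\|S(t)P_Nf\|_{L^3L^\infty}\lesssim N^{-1/6}\|P_Nf\|_{\mathcal H}$. For $N\ge1$ this follows from (Q3) and Bernstein. For $N\le1$, interpolate (2.2) with the $L^\infty_{t,x}$ Bernstein bound. Summing squares bounds $b$ when $\Phi=0$, and Minkowski's inequality handles $\Phi$.

If $d\ge4$, then (Q4), duality and the Christ–Kiselev lemma bound $H^{1/2}u$ and $\nabla u$ in $L^\infty L^2\cap L^q_{t,x}$. By (Q1), $b$ is dominated by the maximal function of $H^{1/2}u$.

Finally, summing two geometric series gives
$$\sum_N\min(|P_Nu|,\varepsilon N^\gamma)\le\sum_N\min(bN^{-\beta},\varepsilon N^\gamma)\lesssim\varepsilon^{1-\kappa}b^\kappa.\tag{2.3}$$
Since $|P_Nu|\lesssim N^\gamma\|u\|_{L^\infty\mathcal H}$, this bounds the last term. ∎

### 2.3. Local theory

A *solution* on $D\in\mathcal D$ is a function $u\in C(I;\dot H^1_0(D))$ satisfying Duhamel's formula, with $u\in Y$ and $\nabla u\in W$ on compact subintervals. We have
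$$\|\nabla F(u)\|_{W'}\lesssim\|u\|_Y^\alpha\|\nabla u\|_W,\qquad\|F(u)-F(v)\|_{W'}\lesssim(\|u\|_Y+\|v\|_Y)^\alpha\|u-v\|_W.$$
On compact intervals, $F(u)\in L^2_{t,x}\cap L^\infty_tL_x^{2d/(d+2)}\subset W'$. The Duhamel operator maps $W'$ to $W$. So the standard contraction in the metric $\|u-v\|_W$ [CW] gives local existence and uniqueness in every dimension.

Energy is conserved, and so is mass when it is finite. As usual, one checks this by applying $\Pi_L=\sum_{1/L\le N\le L}P_N$ to the equation and letting $L\to\infty$. We record two further facts.

**(L1)** If $E(u)\le E$ and $\|u\|_{Y(I)}\le\Lambda$, then all norms in Lemma 2 are at most $C(E,\Lambda)$. To see this, split $I$ into intervals of small $Y$ norm. Hence $S(-t)u(t)$ converges at the endpoints of $I$. So $u$ extends past a finite endpoint and scatters at an infinite one.

**(L2)** A weakly continuous distributional solution $U\in L^\infty\dot H^1_0\cap Y$ with $\nabla U\in W$ is a solution. Indeed, $U$ minus its Duhamel expression solves the linear equation with zero data, and hence vanishes.

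### 2.4. Local smoothing at all scales

For a real vector field $X$ and a regular solution of $(i\partial_t-H)z=\Phi$ on $\Omega$, integration by parts gives the Morawetz identity

$$\begin{aligned}\frac d{dt}\,2\operatorname{Im}\!\int\bar z\,X\cdot\nabla z={}&\int4\operatorname{Re}(\partial_jX^k\,\partial_j\bar z\,\partial_kz)-|z|^2\Delta\operatorname{div}X\\&+\operatorname{Re}\!\int\bar\Phi\,(4X\cdot\nabla z+2z\operatorname{div}X)+2\!\int_{\partial\Omega}X\cdot\nu\,|\partial_\nu z|^2.\end{aligned}\tag{2.4}$$

An *$M$-box* is a set $Q=J\times B(y,1/M)$, where $J$ is an interval of length $M^{-2}$.

**Lemma 3.** *On each $(\Omega-x)/\lambda\in\mathcal D$, uniformly over $M$-boxes $Q$,*
$$M^2\iint_Q|\nabla S(t)P_Nf|^2\lesssim\min(1,M/N)^\sigma\|P_Nf\|_{\mathcal H}^2.$$

*Proof.* By scaling we work on $\Omega$. The case $M\ge N$ is trivial, so let $M\le N$. Put $z=S(t)P_Nf$ and normalize $\|z\|_{\mathcal H}=1$. Fix an open ball $B_0\supset K$ and let $\ell(t)=\|z(t)\|^2_{H^1(B_0)}\lesssim1$.

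If $N\le1$, then (2.1) and (2.2) give $\int\ell\lesssim N^{d-4}\le N^{-1}$. If $N\ge1$, then (2.1) and (Q2) give $\int_J\ell\lesssim\min(M^{-2},N^{-2\sigma})$. Bound this minimum by the geometric mean if $M\ge1$, and by $N^{-\sigma}$ if $M\le1$. In all cases,
$$N^{-1}+\int_J\ell\,dt\lesssim M^{-1}(M/N)^\sigma.\tag{2.5}$$

As in [PV], apply (2.4) with a field supported in $B_0$ and equal to $\nu$ on $\partial\Omega$. This bounds $\int_J\int_{\partial\Omega}|\partial_\nu z|^2$ by (2.5).

Now apply (2.4) with $X=\nabla a$, where $a=(M^{-2}+|x-y|^2)^{1/2}$. We have $|\nabla a|\le1$, $\Delta^2a\le0$ and $\nabla^2a\ge0$ everywhere, and $\nabla^2a\gtrsim M$ on $B(y,1/M)$. Hence $M\iint_Q|\nabla z|^2$ is also bounded by (2.5). ∎

## 3. Frames and weak limits

Assume $0\in\Omega$. A *frame* is a sequence $(\lambda_n,x_n,t_n)\in2^{\mathbb Z}\times\Omega\times\mathbb R$. In the variables of the frame, $u$ becomes
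$$\lambda_n^\gamma u(t_n+\lambda_n^2s,\;x_n+\lambda_ny),\qquad y\in D_n=(\Omega-x_n)/\lambda_n.$$
This preserves the equation, the energy and the $Y$ norm. Let $S_n$ be the linear flow on $D_n$. After passing to a subsequence, a frame has one of three types and a limit domain $D_\infty$.

* **Compact:** $\lambda_n\sim1$ and $x_n$ is bounded. We then rescale with $(1,0,t_n)$ instead, so that $D_n=D_\infty=\Omega$.
* **Far:** $\lambda_n+|x_n|\to\infty$. Here $D_\infty=\mathbb R^d$. Put $\zeta_n=-x_n/\lambda_n$. Either $\zeta_n\to\zeta$ and $\lambda_n\to\infty$, so the obstacle shrinks to $\zeta$; or $|\zeta_n|\to\infty$ and $|x_n|\to\infty$, so it leaves every compact set.
* **Concentrating:** $\lambda_n\to0$ and $x_n\to x_0\in\overline\Omega$. Here $D_n$ converges to $D_\infty$, which is $\mathbb R^d$ or a half-space.

Let $\mathcal T=C_c^\infty(D_\infty)$, except that $\mathcal T=C_c^\infty(\mathbb R^d\setminus\{\zeta\})$ if the obstacle shrinks to $\zeta$. Since $d\ge3$, the space $\mathcal T$ is dense in $\dot H^1_0(D_\infty)$. Each $g\in\mathcal T$ lies in $C_c^\infty(D_n)$ for large $n$. Weak limits of functions in $\dot H^1_0(D_n)$ lie in $\dot H^1_0(D_\infty)$. Convergence in the next lemma is in $\dot H^1(\mathbb R^d)$.

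**Lemma 4.** *Let $u_n$ be solutions on $D_n$ between times $0$ and $s_n$, with bounded energies and $Y$ norms. Suppose $s_n\to s\in\mathbb R$ and $u_n(0)\rightharpoonup\varphi$. Then the solution $U$ on $D_\infty$ with data $\varphi$ exists up to time $s$, and*
$$u_n(s_n)\rightharpoonup U(s),\qquad \|U\|_{Y([0,s])}\le\liminf\|u_n\|_Y.$$
*If $u_n(0)\to\varphi$ strongly, then $u_n(s_n)\to U(s)$ strongly. The same holds for the linear equation.*

*Proof.* Extend $u_n$ constantly beyond $s_n$. For $g\in\mathcal T$, the functions $t\mapsto\int u_n(t)\bar g$ are uniformly Lipschitz. So a subsequence converges weakly, uniformly in time, to some $U$.

By Rellich's theorem, $F(u_n(t))\to F(U(t))$ in $L^1_{\rm loc}$. Thus $U$ solves the equation tested against $\mathcal T$, and by density it solves it in $D_\infty$. The bounds of (L1) pass to the limit. By (L2) and uniqueness, $U$ is the solution with data $\varphi$.

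If the data converge strongly, then $E(u_n(s_n))\to E(\varphi)=E(U(s))$. Both terms of the energy are weakly lower semicontinuous, so the $\dot H^1$ norms converge. ∎

## 4. Weak dispersion

**Theorem 5.** *For every frame, every $g\in\mathcal T$ and every sequence $|s_n|\to\infty$,*
$$\sup_y\|S_n(s_n)g\|_{L^2(B(y,1))}\to0.$$

### 4.1. Two facts about rays

**(R1)** *For $x,y\in\overline\Omega$, the set $\{\xi:e(x,\xi)=y\}$ is closed and has measure zero.*

For each unit vector $\omega$, the curve $s\mapsto e(x,s\omega)$ has unit speed almost everywhere. So it equals $y$ only on a null set of $s$. Now integrate in polar coordinates.

**(R2)** *For each $x\in\overline\Omega$, almost every ray from $x$ is unbounded.*

Only (II) needs proof. A bounded ray reflects transversally from the two bodies alternately, infinitely often. Take two bounded rays from $x$ whose first reflections are on the same body. Denote their vertices by $p_j,p_j'$, where $p_0=p_0'=x$. Denote their outgoing directions by $\omega_j,\omega_j'$ and their segment lengths by $l_j,l_j'$.

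Put $A_j=(p_j-p_j')\cdot(\omega_j-\omega_j')$. A reflection adds a positive multiple of $\nu$ to the direction, so convexity gives
$$A_{j+1}\ge(p_{j+1}-p_{j+1}')\cdot(\omega_j-\omega_j')=A_j+\tfrac12(l_j+l_j')|\omega_j-\omega_j'|^2.$$
The $A_j$ are bounded and the lengths are bounded below. Hence $\omega_j-\omega_j'\to0$, and so $A_j\to0$. Since $A_0=0$ and $A_j$ is nondecreasing, $\omega_0=\omega_0'$. Thus at most two rays from $x$ are bounded.

### 4.2. Two semiclassical lemmas

Let $h=h_n\to0$. A bounded sequence $f_n$ in $L^2$ has, along a subsequence, a semiclassical measure $\mu$, defined by $\langle a(x,hD)f_n,f_n\rangle\to\int a\,d\mu$ for $a\in C_c^\infty$ [Z, Ch. 5]. We use these standard properties.

* If $h\nabla f_n$ is bounded in $L^2$, the $x$-marginal of $\mu$ is the vague limit of $|f_n|^2dx$.
* Under a unitary change of variables, $\mu$ is transported by the cotangent lift.
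* The measure of a sum of two sequences is at most twice the sum of their measures.
* If $p_n\to p$, then $h^{-d/2}g((x-p_n)/h)$ has measure $\delta_p\otimes(2\pi)^{-d}|\hat g|^2d\xi$.

**Lemma 6.** *Let $O\subset\mathbb R^d$ be open, and suppose*
$$ih\partial_tv_n=(hD\cdot G_nhD+h^2V_n)v_n\quad\text{on }[0,\tau]\times O.$$
*Assume that $V_n$ is real and uniformly bounded, that $G_n$ is real symmetric with $\limsup\|G_n-\mathrm{Id}\|_{C^{0,1}(O)}\le\varepsilon$, and that $v_n$ and $h\nabla v_n$ are bounded in $L^\infty_tL^2(O)$. Let $\mu_0,\mu_\tau$ be the measures of $v_n(0),v_n(\tau)$. Let $a\in C_c^\infty$ be such that $a_t(x,\xi)=a(x-2t\xi,\xi)$ is supported over $O$ for $0\le t\le\tau$. Then*
$$\Big|\int a_\tau\,d\mu_\tau-\int a\,d\mu_0\Big|\le C\varepsilon,$$
*where $C$ depends only on $a,\tau,O$ and the bounds on $v_n,h\nabla v_n$.*

*Proof.* Let $A=\chi a_t(x,hD)\chi$, where $\chi\in C_c^\infty(O)$ equals $1$ near the $x$-supports of all the $a_t$. If $P$ is the operator in the equation, then
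$$\tfrac d{dt}\langle Av_n,v_n\rangle=\langle(\partial_tA+\tfrac ih[P,A])v_n,v_n\rangle.$$
We have $\partial_tA+\frac ih[-h^2\Delta,A]=O(h)$, and the potential also contributes $O(h)$. If $c$ is an entry of $G_n-\mathrm{Id}$, then
$$[hD_j\,c\,hD_k,A]=hD_j[c,A]hD_k+[hD_j,A]\,c\,hD_k+hD_j\,c\,[hD_k,A].$$
Here $\|[hD_j,A]\|\lesssim h$, and $\|[c,A]\|\lesssim h\operatorname{Lip}(c)$ by Schur's test. Move the outer derivatives onto $v_n$ and integrate in time. ∎

**Lemma 7.** *Let $a\in C_c^\infty(\Omega\times(\mathbb R^d\setminus0))$, let $\tau_n\to\tau>0$, and let $Z\subset\overline\Omega$ be compact. Suppose $e(x,\pm2\tau\xi)\notin Z$ on $\operatorname{supp}a$, for both signs. Then*
$$\|1_Z\,e^{-ih\tau_nH}a(x,hD)\|_{L^2\to L^2}\to0.$$

*Proof.* By continuity of $e$ and a partition of unity, we may assume the following. There are a closed cone $\Gamma$ with compact base in $\Omega$ and a compact interval $I\subset(0,\infty)$ such that $\operatorname{supp}a$ lies in the interior of $\Gamma\cap\{|\xi|\in I\}$, and
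$$e(x,\pm s\xi/|\xi|)\notin Z\qquad\text{for }(x,\xi)\in\Gamma,\ s\in2\tau I.$$

Choose a classical pseudodifferential operator $A$ of order zero, with kernel compactly supported in $\Omega\times\Omega$ and microsupport in $\Gamma$. Require it to be microlocally the identity on a conic neighbourhood of $\operatorname{supp}a$. Choose an even $m\in C_c^\infty$, supported in the interior of $\pm I$, with $m(|\xi|)=1$ near $\operatorname{supp}a$.

By finite propagation speed, $m(h\sqrt H)a(x,hD)=m(h|D|)a(x,hD)+O(h^\infty)$. Hence $(1-m(h\sqrt H)A)\,a(x,hD)\to0$ in norm. It therefore suffices to estimate
$$e^{-ih\tau_nH}m(h\sqrt H)Af=\int k_n(s)\cos(s\sqrt H)Af\,ds,$$
where
$$k_n(s)=\frac1{2\pi h}\int e^{i(s\lambda-\tau_n\lambda^2)/h}m(\lambda)\,d\lambda.$$

Let $\theta\in C_c^\infty(\pm2\tau I)$ equal $1$ near $2\tau\operatorname{supp}m$. Nonstationary phase gives $\|(1-\theta)k_n\|_{L^1}=O(h^\infty)$.

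By (Q6), $w(s)=\theta(s)1_Z\cos(s\sqrt H)Af$ belongs to $C^2_c(\mathbb R;L^2(Z))$ for every $f\in L^2$. By the closed graph theorem its $C^2$ norm is $O(\|f\|_2)$. So its Fourier transform in $s$ is $O(h^2\|f\|_2)$ at frequencies of size $1/h$. It follows that $\int k_nw\,ds=O(h\|f\|_2)$ in $L^2(Z)$. ∎

### 4.3. Proof of Theorem 5

By complex conjugation we may assume $s_n\to+\infty$. It suffices to prove the claim along a subsequence of any given subsequence.

We use the following consequence of Duhamel's formula. If $w$ is a free solution on $\mathbb R^d$ and $\chi=1$ near the obstacle, then for $t\ge T$,
$$\|S(t-T)(1-\chi)w(T)-(1-\chi)w(t)\|_2\le\int_T^\infty\|[\Delta,\chi]w(s)\|_2\,ds.\tag{4.1}$$

**Compact frames.** The function $t\mapsto\sup_y\|S(t)g\|_{L^2(B(y,1))}$ is Lipschitz, and it lies in $L^p(\mathbb R)$ by Lemma 2. So it tends to zero.

**Far frames.** Let $w=e^{it\Delta}g$, so that $|w|+|\nabla w|\lesssim(1+|t|+|x|)^{-d/2}$. The obstacle lies in $B(\zeta_n,r_n)$ with $r_n=1+C/\lambda_n$. Let $\chi_n$ be a cutoff at scale $r_n$, equal to $1$ on this ball.

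For fixed $T\ge1$ put $\rho_n=r_n/(T+|\zeta_n|)$. In both alternatives of §3, $\limsup\rho_n\le1/T$. The right side of (4.1) is $O(\rho_n^{d/2-1})$, and $\|\chi_nw(T)\|_2\lesssim\rho_n^{d/2}$. By Lemma 4 and conservation of mass, $S_n(T)g\to w(T)$ in $L^2$. Therefore
$$\limsup_n\|S_n(s_n)g-(1-\chi_n)w(s_n)\|_2\lesssim T^{-1/2}.$$
Since $\|w(s_n)\|_\infty\to0$ and $T$ is arbitrary, the claim follows.

**Concentrating frames.** Return to $\Omega$ and put
$$h=\lambda_n,\qquad T_n=hs_n,\qquad v_n(t)=e^{-ihtH}\big[h^{-d/2}g((\cdot-x_n)/h)\big].$$
We must show that $\|v_n(T_n)\|_{L^2(B(y_n,h))}\to0$ for every sequence $y_n$. The norms $\|h\nabla v_n(t)\|_2$ are bounded. Differentiating the second moment gives
$$\||x-x_n|\,v_n(t)\|_2\lesssim h+t.\tag{4.2}$$
So we may assume $|y_n-x_n|\lesssim T_n$.

*Doubling.* If $x_0\in\partial\Omega$, take boundary normal coordinates $x=\Psi(z)$, in which $\Omega=\{z_d>0\}$ and $\Psi(0)=x_0$. After a rotation, $D\Psi(0)=\mathrm{Id}$. Let $\tilde v_n$ be the odd extension of $|\det D\Psi|^{1/2}v_n\circ\Psi$.

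The metric has no mixed normal–tangential terms. So on a fixed ball around $0$, $\tilde v_n$ solves an equation as in Lemma 6. Its coefficients $G,V$ are even extensions of smooth functions. Thus $G$ is Lipschitz, $G(0)=\mathrm{Id}$, and $V$ is bounded.

Let $p_n=\Psi^{-1}(x_n)\to0$. Up to $o(1)$ in $L^2$, $\tilde v_n(0)$ equals $h^{-d/2}g((z-p_n)/h)$ minus its mirror image.

If $x_0\in\Omega$, use the same notation with $\Psi(z)=x_0+z$ and no reflection.

*Case 1: $T_n\to0$.* Substitute $z=p_n+T_nw$ and $t=T_ns$, preserving $L^2$ norms. The semiclassical parameter becomes $h/T_n=1/s_n\to0$. The coefficients $G(p_n+T_nw)$ tend to $\mathrm{Id}$ in $C^{0,1}_{\rm loc}$.

The measure at $s=0$ is dominated by a sum of at most two measures $\delta_p\otimes\rho(\xi)d\xi$. By Lemma 6, the measure at $s=1$ is its image under $(w,\xi)\mapsto(w+2\xi,\xi)$. Its spatial marginal therefore has no atoms. The rescaled balls have bounded centres and vanishing radii, so their mass tends to zero.

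*Leaving the boundary.* The remaining cases use the following statement.

**(∗)** *Let $\Xi\subset\mathbb R^d\setminus0$ be open and of full measure, and let $\delta>0$. There is a compact set $\Xi'\subset\Xi$ with this property. For every neighbourhood $\mathcal U$ of $\{x_0\}\times\Xi'$ and all sufficiently small rational $\varepsilon>0$, there is $a\in C_c^\infty(\mathcal U\cap(\Omega\times(\mathbb R^d\setminus0)))$ with*
$$\limsup_n\|v_n(\varepsilon)-a(x,hD)v_n(\varepsilon)\|_2^2\le\delta.$$

To prove (∗), pass to a subsequence along which the measures $\mu_\varepsilon$ of $v_n(\varepsilon)$ and $\tilde\mu_\varepsilon$ of $\tilde v_n(\varepsilon)$ exist for all rational $\varepsilon\ge0$.

Suppose $x_0\in\partial\Omega$. Then $\tilde\mu_0=\delta_0\otimes\rho\,d\xi$, where $\rho$ is even in $\xi_d$ and $\int\rho=2\|g\|_2^2$. Choose $\chi\in C_c^\infty(\Xi\cap\{\xi_d>0\};[0,1])$ with $\int\chi\rho>\|g\|_2^2-\delta$, and put $\Xi'=\operatorname{supp}\chi$. Choose $\phi\in C_c^\infty(\mathbb R^d;[0,1])$ with $\phi(0)=1$, supported in $\{|w|<\min_{\Xi'}\xi_d\}$.

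Substitute $z=\varepsilon w$ and $t=\varepsilon s$. On a fixed ball, $G(\varepsilon w)-\mathrm{Id}=O(\varepsilon)$ in $C^{0,1}$. So Lemma 6 gives, for small $\varepsilon$,
$$\int\phi(z/\varepsilon-2\xi)\chi(\xi)\,d\tilde\mu_\varepsilon\ge\int\chi\rho-C\varepsilon\ge\|g\|_2^2-\delta.$$
The integrand is supported in $\{z_d>0\}$, within $O(\varepsilon)$ of $\{0\}\times\Xi'$. The cotangent lift of $\Psi$ maps its support to a compact set $C_\varepsilon\subset\mathcal U\cap(\Omega\times(\mathbb R^d\setminus0))$ with $\mu_\varepsilon(C_\varepsilon)\ge\|g\|_2^2-\delta$.

Take $0\le a\le1$ equal to $1$ on $C_\varepsilon$. The limit in (∗) is then $\|g\|_2^2-\int(2a-a^2)\,d\mu_\varepsilon\le\delta$. If $x_0\in\Omega$, then $\int\rho=\|g\|_2^2$, and the same proof works without the conditions on $\xi_d$. This proves (∗).

*Case 2: $T_n\to T\in(0,\infty)$.* We may assume $y_n\to y\in\overline\Omega$. By (R1), the set
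$$\Xi=\{\xi\ne0:\ e(x_0,2T\xi)\ne y,\ e(x_0,-2T\xi)\ne y\}$$
is open and has full measure. Apply (∗). By continuity of $e$, we can choose $\mathcal U$ and a compact neighbourhood $Z$ of $y$ in $\overline\Omega$ so that $e(x,\pm2(T-\varepsilon)\xi)\notin Z$ on $\operatorname{supp}a$ for small $\varepsilon$. Lemma 7 gives $\limsup\|v_n(T_n)\|^2_{L^2(Z)}\le\delta$. Since $\delta$ is arbitrary, this case is done.

*Case 3: $T_n\to\infty$.* Fix $R$ with $K\cup\{x_0\}\subset B_{R-1}$. A ray that exits $\overline B_R$ continues along a straight line and never returns. So, by (R2), the set $\Xi$ of $\xi\ne0$ for which both rays from $(x_0,\pm\xi)$ are unbounded is open and has full measure.

Apply (∗). By compactness of $\Xi'$, we can choose $\mathcal U$ and $T_0$ so that, on $\operatorname{supp}a$,
$$|e(x,\pm2\tau\xi)|>R\ \text{ for }\tau\ge T_0,\qquad |e(x,\pm2\tau\xi)|\to\infty\ \text{ uniformly as }\tau\to\infty.$$

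Put $f_n(s)=e^{-ih(T_0+s)H}a(x,hD)v_n(\varepsilon)$. Pass to a subsequence along which $f_n(s)$ has a measure $\mu^s$ for every rational $s\ge0$. By Lemma 7, no $\mu^s$ has mass over $B_R$, and $\mu^s$ has no mass over any given bounded set when $s$ is large.

By Lemma 6 with $G_n=\mathrm{Id}$, if $(x,\xi)\in\operatorname{supp}\mu^0$, then $(x+2s\xi,\xi)\in\operatorname{supp}\mu^s$ as long as the segment stays in $\Omega$. Hence $\xi\ne0$, and the half-line never enters $B_R$. So $\mu^0$ is carried by the open set
$$\mathcal O=\{(x,\xi):\ \xi\ne0,\ (x+[0,\infty)\xi)\cap\overline B_{R-1/2}=\emptyset\}.$$

As in (4.2), $|x|f_n(0)$ and $h\nabla f_n(0)$ are bounded in $L^2$. So $\mu^0$ has mass $\lim\|f_n(0)\|_2^2$. Thus there is a real $b\in C_c^\infty(\mathcal O)$ such that $\psi_n=b(x,hD)^*f_n(0)$ satisfies $\limsup\|f_n(0)-\psi_n\|_2^2\le\delta$. By Schur's test, $\|\psi_n\|_1\lesssim1$. Also
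$$e^{ihs\Delta}\psi_n(x)=(2\pi h)^{-d}\iint e^{i((x-y)\cdot\xi-s|\xi|^2)/h}\,b(y,\xi)f_n(0,y)\,dy\,d\xi.$$

For $x\in B_{R-1/2}$ and $s\ge0$, we have $|x-y-2s\xi|\gtrsim1+s$ on $\operatorname{supp}b$. Integrating by parts in $\xi$, this free solution and its gradient are $O(h^k(1+s)^{-k})$ on $B_{R-1/2}$ for every $k$. By (4.1), with $\tau_n=T_n-T_0-\varepsilon$,
$$\limsup_n\|v_n(T_n)-e^{ih\tau_n\Delta}\psi_n\|_2\le2\sqrt\delta.$$
The free dispersive estimate gives
$$\|e^{ih\tau_n\Delta}\psi_n\|_{L^2(B(y_n,h))}\lesssim h^{d/2}(h\tau_n)^{-d/2}\to0.$$
Since $\delta$ is arbitrary, Theorem 5 is proved. ∎

## 5. Bubbles and weak scattering

**Lemma 8.** *Let $u$ be a solution on $D\in\mathcal D$ and a compact interval $I$, with $E(u)\le E$ and $\|u\|_{Y(I)}\le\Lambda$.*

**(a)** *For each $\eta>0$ there are $M_i$-boxes $Q_i$, at most $L(E,\Lambda,\eta)$ in number, and a function $a\ge0$ with $\|a\|_{Y(I)}\le\eta$, such that*
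$$|u|\le a+C(E)\sum_iM_i^\gamma1_{Q_i}.$$

**(b)** *If $\|u\|_{Y(I)}=1$, there are $N\in2^{\mathbb Z}$, $x\in D$ and $[t,t+cN^{-2}]\subset I$ such that*
$$N^d\int_{B(x,R/N)}|u(s)|\ge cN^\gamma\qquad\text{for }t\le s\le t+cN^{-2}.\tag{5.1}$$
*Here $c,R>0$ depend only on $E$.*

*Proof.* Fix $\varepsilon\in(0,1)$. Call $(N,t,x)$ a *peak* if $N^2|I|\ge\varepsilon$ and $|P_Nu(t,x)|\ge\varepsilon N^\gamma$. Let $a(t,x)$ be the sum of $|P_Nu(t,x)|$ over those $N$ for which $(N,t,x)$ is not a peak.

Bernstein gives $\|P_Nu\|_{Y(I)}\lesssim_E(N^2|I|)^{1/p}$. With (2.3) and (L1), this yields
$$\|a\|_{Y(I)}\lesssim_{E,\Lambda}\varepsilon^{1/p}+\varepsilon^{1-\kappa}.$$
Choose $\varepsilon$ so that $\|a\|_{Y(I)}\le\eta$. Constants may now depend on $E,\Lambda,\eta$.

The equation and (Q1) give $|\partial_tP_Nu|\lesssim N^{\gamma+2}$. So at a peak, $|P_Nu(s,x)|\ge\varepsilon N^\gamma/2$ for $s$ in an interval $I'\subset I$ that contains $t$ and has length $cN^{-2}\le N^{-2}$.

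Let $v$ be either $u$ or $P_Nu$. Then $P_Nu$ is obtained from $v$ by an operator as in (Q1), and $\|v(s)\|_{2^*}\lesssim1$. The part of the kernel outside $B(x,R/N)$ contributes $O(N^\gamma/R)$. For large $R$ we get
$$N^d\int_{B(x,R/N)}|v(s)|\gtrsim N^\gamma\qquad(s\in I').\tag{5.2}$$
If $\|u\|_{Y(I)}=1$, take $\eta=\frac12$. Then a peak must exist, and (5.2) with $v=u$ proves (b).

With $v=P_Nu$, (5.2) gives $\int_{I'}\int_{B(x,R/N)}|P_Nu|^r\gtrsim1$, because $\gamma r=d+2$. On the other hand, $\sum_N\|P_Nu\|_{L^r_{t,x}}^r\lesssim1$ by (L1). This is immediate for $d\ge4$. For $d=3$, use $\|P_Nu\|_{10}^{10}\lesssim\|P_Nu\|_\infty^4\|P_Nu\|_{\mathcal H}^6$.

Choose a maximal family of peaks such that, for each $N$, the sets $[t-N^{-2},t+N^{-2}]\times B(x,R/N)$ are disjoint. The two bounds just proved show that the family has bounded cardinality. Every peak lies in the triple of one of these sets with the same $N$. Cover the triples by boundedly many $N$-boxes and use $|P_Nu|\lesssim_EN^\gamma$. This proves (a). ∎

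**Lemma 9.** *Fix a frame and $g\in\mathcal T$, and put $z_n=S_n(s)g$. Let $u_n$ be solutions on $D_n$ and compact intervals $I_n$, with bounded energies and $Y(I_n)$ norms. Then*
$$\lim_{T\to\infty}\limsup_n\int_{I_n\cap\{|s|\ge T\}}\int|\nabla F(u_n)||\nabla z_n|=0.$$

*Proof.* Let $\omega_n(T)$ be the supremum of $M\|\nabla z_n\|_{L^2(Q\cap\{|s|\ge T\})}$ over all $M$ and all $M$-boxes $Q$. Apply Lemma 8(a). Since $\alpha\gamma=2$ and $\|\nabla u_n\|_{L^2(Q_i\cap\{s\in I_n\})}\lesssim M_i^{-1}$, the integral is at most
$$C\eta^\alpha\|\nabla u_n\|_W\|\nabla z_n\|_W+C_\eta\,\omega_n(T).$$
The $W$ norms are bounded. So it suffices to show that $\lim_T\limsup_n\omega_n(T)=0$.

We have $\|P_Ng\|_{\mathcal H}\lesssim\min(N,N^{-1})$ uniformly in $n$. By Lemma 3, boxes with $M\le M_0$ therefore contribute $O(M_0^{\sigma/2})$. Boxes with $M\ge M_0$ contribute at most
$$\sup_{|s|\ge T}\sup_y\|\nabla z_n(s)\|_{L^2(B(y,1/M_0))}.$$
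This vanishes in the double limit by (2.1) and Theorem 5, because $\|Hz_n\|_2=\|\Delta g\|_2$. Finally let $M_0\to0$. ∎

## 6. Counting bubbles

A *divergent sequence* consists of solutions $u_n$ on $\Omega$ with energies bounded by some $E$, together with consecutive compact intervals $J_n^k$, $|k|\le k_n$. We require $k_n\to\infty$ and $\|u_n\|_{Y(J_n^k)}=1$. Any sequence of solutions with bounded energies and $Y$ norms tending to infinity yields one.

For each $k\in\mathbb Z$, Lemma 8(b) on $J_n^k$ gives a frame $\mathcal F^k=(\lambda_n^k,x_n^k,t_n^k)$, with $\lambda_n^k=1/N$. By a diagonal argument we may assume the following.

* Each frame has one of the three types.
* In the variables of $\mathcal F^k$, $u_n(t_n^k)$ converges weakly to some $\varphi^k$.
* For each pair $k,l$, the quantity
$$\Big|\log\frac{\lambda_n^k}{\lambda_n^l}\Big|+\frac{|x_n^k-x_n^l|}{\lambda_n^k}+\frac{|t_n^k-t_n^l|}{(\lambda_n^k)^2}$$
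is bounded or tends to infinity. We call the frames *equivalent* or *orthogonal* accordingly.

Let $U^k$ be the maximal solution with data $\varphi^k$ on the limit domain. By (5.1) and Rellich's theorem, $\|\varphi^k\|_{\mathcal H}\gtrsim_E1$. Conservation of energy then gives $c_1=c_1(E)>0$ such that
$$\|U^k(s)\|_{\mathcal H}\ge2c_1\qquad\text{for all }k,s.\tag{6.1}$$

A *wave attached to a frame* is a sequence of linear solutions on $\Omega$ that equal $S_n(s-s_n)g$ in the variables of the frame, where $g\in\mathcal T$ and $s_n$ is bounded.

**Lemma 10.** *If $z_n,z_n'$ are attached to orthogonal frames, then $\langle z_n,z_n'\rangle_{\mathcal H}\to0$.*

*Proof.* The inner product does not depend on time. It is bounded by $\|Hz_n\|_2\|z_n'\|_2\lesssim\lambda_n'/\lambda_n$, and symmetrically. So we may assume the scales are comparable.

Work in the variables of the first frame, at the time when $z_n'$ is a rescaled test function. If this time tends to $\pm\infty$, write the inner product as $-\int z_n\Delta\bar z_n'$ and use Theorem 5. If it stays bounded, the spatial centres must separate. Then $z_n$ is precompact in $\dot H^1$ by Lemma 4, while $z_n'\rightharpoonup0$. ∎

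**Lemma 11.** *Fix $k$ and $j_0$, and let $\tau_n\in\bigcup_{|j|\le j_0}J_n^j$. Along a subsequence there is a wave $z_n$ attached to $\mathcal F^k$ with $\|z_n\|_{\mathcal H}=1$ and*
$$\liminf_n|\langle u_n(\tau_n),z_n(\tau_n)\rangle_{\mathcal H}|\ge c_1.$$

*Proof.* Work in the variables of $\mathcal F^k$, where $\tau_n$ becomes $s_n$. The $Y$ norms of $u_n$ between $0$ and $s_n$ are bounded.

If $s_n\to s\in\mathbb R$, then $u_n(s_n)\rightharpoonup U^k(s)$ by Lemma 4. By (6.1) and density, there is a unit vector $g\in\mathcal T$ with $|\langle U^k(s),g\rangle_{\mathcal H}|\ge c_1$. Take $z_n=S_n(\cdot-s_n)g$.

Suppose $s_n\to+\infty$; the other sign is identical. By Lemma 4, $U^k$ has finite $Y$ norm on $[0,\infty)$. By (L1), $S_\infty(-T)U^k(T)$ converges to some $U_+$, where $S_\infty$ is the linear flow on $D_\infty$. By (6.1), $\|U_+\|_{\mathcal H}\ge2c_1$. Choose a unit vector $g\in\mathcal T$ with $|\langle U_+,g\rangle_{\mathcal H}|\ge c_1$, and put $z_n=S_n(s)g$.

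For fixed $T$, Lemma 4 shows that $u_n(T)$ converges weakly and $z_n(T)$ converges strongly. Hence
$$\lim_{T\to\infty}\lim_n\langle u_n(T),z_n(T)\rangle_{\mathcal H}=\langle U_+,g\rangle_{\mathcal H}.$$
By Duhamel's formula,
$$\langle u_n(s_n),z_n(s_n)\rangle_{\mathcal H}-\langle u_n(T),z_n(T)\rangle_{\mathcal H}=-i\int_T^{s_n}\!\!\int\nabla F(u_n)\cdot\nabla\bar z_n.$$
The right side vanishes in the same double limit by Lemma 9. ∎

**Proposition 12.** *For some $k_0$, the frame $\mathcal F^{k_0}$ is compact and $U^{k_0}$ has infinite $Y$ norm on its lifespan.*

*Proof.* Suppose $L$ of the frames are pairwise orthogonal. Apply Lemma 11 to each, with the same times $\tau_n\in J_n^0$. By Lemma 10 the resulting waves are asymptotically orthonormal. Bessel's inequality gives $Lc_1^2\le2E$.

So there are finitely many equivalence classes, and one class $\mathcal K\subset\mathbb Z$ is infinite. Fix $k_0\in\mathcal K$ and work in its variables. After a further diagonal extraction, the relative scales, centres and times of all frames in $\mathcal K$ converge. The time intervals in (5.1) then converge to intervals $I^k$, $k\in\mathcal K$. These have disjoint interiors and are ordered by $k$.

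By Lemma 4, $U^{k_0}$ is defined on each $I^k$ and is the weak limit of $u_n$ there. By Rellich's theorem, (5.1) passes to the limit. Since (5.1) and the $Y$ norm are scale invariant, Hölder's inequality gives
$$\|U^{k_0}\|_{Y(I^k)}\ge c_2(E)>0\qquad(k\in\mathcal K).\tag{6.2}$$
Thus $U^{k_0}$ has infinite $Y$ norm. By (Q5), its domain is neither $\mathbb R^d$ nor a half-space. So the frame is compact. ∎

## 7. Proof of Theorem 1

### Global existence, and small mass

For the compact frame in Proposition 12, (5.1) holds with $N\sim1$. So both $|J_n^{k_0}|$ and $\|u_n\|_{L^2}$ are bounded below along the subsequence. Hence there is no divergent sequence whose total time length tends to zero, and none whose mass tends to zero.

The first fact gives, for each $E$, constants $\tau,C>0$ such that $\|u\|_{Y(I)}\le C$ whenever $E(u)\le E$ and $|I|\le\tau$. With (L1), this proves global existence and the bound in (a). Lemma 4 with $D_n=\Omega$ gives continuous dependence, uniformly on compact time intervals.

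The second fact, with (L1), proves the first assertion of (c).

### Reduction to a compact orbit

Suppose (1.1) fails. Let $E_c<\infty$ be the infimum of $\liminf E(u_n)$ over divergent sequences. By diagonalization, some divergent sequence has $E(u_n)\to E_c$. Every solution with infinite $Y$ norm has energy at least $E_c$.

Consider any divergent sequence with $E(u_n)\to E_c$. Take $k_0$ from Proposition 12, and write $t_n=t_n^{k_0}$, $\varphi=\varphi^{k_0}$ and $U=U^{k_0}$. Then $E(\varphi)\ge E_c$. Weak lower semicontinuity forces $E(\varphi)=E_c$ and $u_n(t_n)\to\varphi$ strongly.

We claim that every $\mathcal F^k$ is equivalent to $\mathcal F^{k_0}$. Suppose $\mathcal F^k$ is not. Lemma 11 gives a unit wave $z_n$ attached to $\mathcal F^k$ with
$$\liminf|\langle u_n(t_n),z_n(t_n)\rangle_{\mathcal H}|\ge c_1.$$
Choose $g\in C_c^\infty(\Omega)$ with $\|g-\varphi\|_{\mathcal H}<c_1/2$. The wave $S(t-t_n)g$ is attached to $\mathcal F^{k_0}$, and its inner product with $z_n$ does not tend to zero. This contradicts Lemma 10.

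The claim has two consequences.

1. The bound (6.2) holds for all $k\in\mathbb Z$. So $U$ has infinite $Y$ norm on both half-lines.
2. Since $J_n^0\subset[t_n^{-1},t_n^1]$, any times $\tau_n\in J_n^0$ stay within bounded distance of $t_n$. By Lemma 4, $u_n(\tau_n)$ has a strongly convergent subsequence.

Now let $\tau_n$ be arbitrary times. By the first consequence, the constant sequence $u_n=U$ can be made into a divergent sequence with $\tau_n\in J_n^0$. Its energy is $E_c$, so the second consequence applies to it. Hence $U(\tau_n)$ has a convergent subsequence. Thus $U$ is a nonzero solution with precompact orbit.

Conversely, let $U\ne0$ have a precompact orbit. By conservation of energy, the closure of the orbit does not contain $0$. So $\inf_t\|U(t)\|_{L^2(B_R)}>0$ for some $R$, and $\|U\|_{Y(\mathbb R)}=\infty$. This proves (c).

### Rigidity under (M)

Suppose $U\ne0$ has a precompact orbit. Then $\int|U(t)|^{2^*}\ge c_0>0$ for all $t$, and
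$$\epsilon(R):=\sup_t\int_{|x|\ge R}|\nabla U|^2+|U|^{2^*}+\frac{|U|^2}{|x|^2}\longrightarrow0\qquad(R\to\infty),$$
by compactness and the Sobolev and Hardy inequalities.

Let $X_R=\theta(x/R)X$, where $\theta\in C_c^\infty(B_2)$ equals $1$ on $B_1$ and $K\subset B_R$. Put
$$\mathcal M(t)=2\operatorname{Im}\int\bar U\,X_R\cdot\nabla U,\qquad\text{so that}\quad|\mathcal M(t)|\lesssim R^2.$$

Apply (2.4) to $\Pi_LU$, integrate in time, and discard the boundary term, which is nonnegative by (M). Then let $L\to\infty$. This is legitimate because, on compact time intervals, $\Pi_LU\to U$ in $C_t\mathcal H$ and $\Pi_LF(U)\to F(U)$ in $L^2_{t,x}$. The forcing term becomes $\frac4d\int|U|^{2^*}\operatorname{div}X_R$.

On $B_R$, the gradient term is nonnegative and $\operatorname{div}X_R=\operatorname{tr}\mathsf A>0$ is constant. Outside $B_R$, we have $|\nabla X_R|\lesssim1$ and $|\Delta\operatorname{div}X_R|\lesssim|x|^{-2}$. Therefore
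$$\mathcal M(T)-\mathcal M(0)\ge T\Big(\frac4d\,c_0\operatorname{tr}\mathsf A-C\epsilon(R)\Big).$$
Fix $R$ so that the bracket is positive, and let $T\to\infty$. This contradicts the bound on $\mathcal M$.

So (1.1) holds by (c), and scattering follows from (L1). This proves (b) and completes the proof of Theorem 1. ∎

## References

[BSS] M. Blair, H. Smith, C. Sogge, *Strichartz estimates and the nonlinear Schrödinger equation on manifolds with boundary*, Math. Ann. 354 (2012).

[Bo] J. Bourgain, *Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case*, J. Amer. Math. Soc. 12 (1999).

[Bu] N. Burq, *Smoothing effect for Schrödinger boundary value problems*, Duke Math. J. 123 (2004).

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *On nonlinear Schrödinger equations in exterior domains*, Ann. Inst. H. Poincaré Anal. Non Linéaire 21 (2004).

[CW] T. Cazenave, F. Weissler, *The Cauchy problem for the critical nonlinear Schrödinger equation in $H^s$*, Nonlinear Anal. 14 (1990).

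[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$*, Ann. of Math. 167 (2008).

[D] B. Dodson, *Global well-posedness and scattering for the defocusing, energy-critical, nonlinear Schrödinger equation in the exterior of a convex obstacle when $d=4$*, arXiv:1112.0710.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[IoP] A. Ionescu, B. Pausader, *The energy-critical defocusing NLS on $\mathbb T^3$*, Duke Math. J. 161 (2012).

[I] O. Ivanovici, *On the Schrödinger equation outside strictly convex obstacles*, Anal. PDE 3 (2010).

[IP] O. Ivanovici, F. Planchon, *On the energy critical Schrödinger equation in 3D non-trapping domains*, Ann. Inst. H. Poincaré Anal. Non Linéaire 27 (2010).

[J] C. Jao, *The quintic NLS on perturbations of $\mathbb R^3$*, arXiv:1607.03851.

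[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[KM] C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schrödinger equation in the radial case*, Invent. Math. 166 (2006).

[KVZ1] R. Killip, M. Visan, X. Zhang, *Quintic NLS in the exterior of a strictly convex obstacle*, Amer. J. Math. 138 (2016).

[KVZ2] R. Killip, M. Visan, X. Zhang, *Riesz transforms outside a convex obstacle*, Int. Math. Res. Not. (2016).

[Kw] B. Kwak, *Global well-posedness of the energy-critical nonlinear Schrödinger equations on $\mathbb T^d$*, arXiv:2411.18163.

[L] D. Lafontaine, *Strichartz estimates without loss outside two strictly convex obstacles*, arXiv:1709.03836.

[LL] D. Lafontaine, C. Laurent, *On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles*, arXiv:2604.15947.

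[LSZ] D. Li, H. Smith, X. Zhang, *Global well-posedness and scattering for defocusing energy-critical NLS in the exterior of balls with radial data*, Math. Res. Lett. 19 (2012).

[MS] R. Melrose, J. Sjöstrand, *Singularities of boundary value problems I, II*, Comm. Pure Appl. Math. 31 (1978) and 35 (1982).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[RV] E. Ryckman, M. Visan, *Global well-posedness and scattering for the defocusing energy-critical nonlinear Schrödinger equation in $\mathbb R^{1+4}$*, Amer. J. Math. 129 (2007).

[V] M. Visan, *The defocusing energy-critical nonlinear Schrödinger equation in higher dimensions*, Duke Math. J. 138 (2007).

[Z] M. Zworski, *Semiclassical Analysis*, Amer. Math. Soc., 2012.
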